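\documentclass[12pt,a4paper,leqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\rr}[1]{\mathbb R^{#1}}
\newcommand{\zz}[1]{\mathbb Z^{#1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\fy}{\varphi}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\cS}{\mathscr S}
\newcommand{\eabs}[1]{\langle #1\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\supp}{\operatorname{supp}}

\title{A converse of the density theorem for Gabor frames}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the necessary density condition for Gabor frames becomes sufficient after an arbitrarily small perturbation of the points. Let $\fy\neq0$ and its Fourier transform decay exponentially on $\rr d$. Then a relatively separated set $\Lam\subseteq\rr{2d}$ is a uniform limit of sets that generate Gabor frames with window $\fy$ if and only if
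\[
D^-(\Lam)>(2\pi)^{-d},
\]
where $D^-$ is the lower Beurling density. We obtain the same converse for Landau's condition on Paley--Wiener spaces with arbitrary compact spectrum, and for weighted Fock spaces in several variables. As an application we find the critical density of Gabor coefficients for the detection of the Gabor wave front set in a cone.
\end{abstract}

\maketitle

\section{Introduction}

A Gabor frame replaces the short-time Fourier transform by a discrete set of its values without loss of information. Rodino and Wahlberg \cite{RW} used this to read off H\"ormander's global wave front set \cite{Hormander1} from the decay of Gabor coefficients, on a lattice assumed fine enough to generate a frame. Behind this assumption lies a central problem of time-frequency analysis: how many coefficients are needed, and where may they be placed?

Write $\Pi(z)f(y)=e^{i\langle y,\xi\rangle}f(y-x)$ for $z=(x,\xi)\in\rr{2d}$, and $V_\fy u(z)=(u,\Pi(z)\fy)$ for $\fy\in\cS(\rr d)$ and $u\in\cS'(\rr d)$. For a set $\Lam\subseteq\rr n$ put
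\[
D^-(\Lam)=\liminf_{L\to\infty}\ \inf_{x\in\rr n}\ L^{-n}\,\#\big(\Lam\cap(x+[0,L)^n)\big).
\]
The density theorem \cite{RS}, in the strict form proved in \cite{GOR}, says that for $\fy\in\cS(\rr d)$
\begin{equation}\label{density}
\{\Pi(\lam)\fy\}_{\lam\in\Lam}\ \mbox{is a frame for } L^2(\rr d)\quad\Longrightarrow\quad D^-(\Lam)>(2\pi)^{-d}.
\end{equation}
The converse holds for separated sets when $d=1$ and $\fy$ is a Gaussian \cite{Lyu,SW}. It fails for odd windows \cite{LN}, and for Gaussians as soon as $d\ge2$ \cite{GL}. For $d\geq2$ there are even lattices above the critical density that carry no frame with a Schwartz window \cite{DLT}. The known sufficient conditions require a larger density or a special structure. For instance, Luef and Wang \cite{LW} obtain Gaussian frames on almost all lattices whose density exceeds the critical one by the factor $d^d/d!$.

Here we show that density is the only obstruction that survives small perturbations. We consider windows $\fy\in\cS(\rr d)$ with the unique continuation property
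\begin{equation}\label{UC}
u\in\cS'(\rr d),\quad V_\fy u=0\ \mbox{on a nonempty open set}\quad\Longrightarrow\quad u=0 .
\end{equation}
This holds whenever $\fy\ne0$ and $\widehat\fy$ both decay exponentially, and it holds for a generic Schwartz function. Our main result is the following, for all $d\geq1$:
\begin{equation}\label{mainintro}
\begin{aligned}
&\mbox{If $\Lam\subseteq\rr{2d}$ is relatively separated and $D^-(\Lam)>(2\pi)^{-d}$,}\\
&\mbox{then for every $\ep>0$ there are points $z_\lam$ with $|z_\lam-\lam|\le\ep$}\\
&\mbox{such that $\{\Pi(z_\lam)\fy\}_{\lam\in\Lam}$ is a frame for $L^2(\rr d)$.}
\end{aligned}
\end{equation}
No structure is assumed of $\Lam$. Together with \eqref{density} this determines the uniform closure of the collection of all sets that generate frames with window $\fy$.

We deduce \eqref{mainintro} from a theorem on integral kernels, which has two further consequences. First, Landau's necessary condition \cite{Landau} for the sampling of functions with a compact spectrum is sufficient in the same sense, in every dimension. Indeed a generic perturbation of any given set is a universal sampling set. Universal sets were first constructed, as special perturbations of a lattice, by Olevskii and Ulanovskii \cite{OU}, and then as quasicrystals by Matei and Meyer \cite{MM}. Second, the same holds for the necessary condition \cite{Lindholm,GHOR} in weighted Fock spaces on $\mathbb C^m$. This gives a counterpart in several variables of the sampling theorem of Berndtsson and Ortega-Cerd\`a \cite{BO}.

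The closest earlier results show that \emph{some} frames exist with density near the critical one, see Balan, Casazza and Landau \cite{BCL}, Gr\"ochenig, Haimi, Ortega-Cerd\`a and Romero \cite{GHOR}, and Bownik and van Velthoven \cite{BV}. There the positions of the points cannot be prescribed. In \eqref{mainintro} we must take exactly one point from each of a given family of tiny balls, and yet obtain a lower bound that is uniform over the whole phase space. A random choice does not achieve this (Example \ref{exrandom}).

Section \ref{prel} fixes the class of kernels. In Section \ref{greedysec} we set aside a small share of the balls, and choose points in the others by a greedy procedure on several scales. This leaves a defect of small dimension in each large cube. In Section \ref{weightsec} we remove the defect with the remaining balls, by the interlacing polynomials of Marcus, Spielman and Srivastava \cite{MSS2}. Their theorem has been applied to sampling in \cite{NOU,FS,BV}. It requires vectors that are small relative to the frame operator, and we arrange this by a reweighting known for matrices from \cite{Cohen}. The main new step, Proposition \ref{weights}, is a maximum principle which bounds the weights from below.

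Section \ref{framesec} contains the results on frames and sampling. In Section \ref{wfsec} we return to the Gabor wave front set, and show that $(2\pi)^{-d}$ is the critical density for its detection in a cone. We do not obtain explicit frame bounds, and we do not treat the dual problem of interpolation.

\section{Preliminaries}\label{prel}

We write $\eabs x=(1+|x|^2)^{1/2}$. A function or sequence is rapidly decreasing if it is $O(\eabs x^{-N})$ for every $N$. The $L^2$ norm is $\|f\|$, and $\|f\|_Q$ is the norm in $L^2(Q)$. The operator $f\mapsto(f,k)k$ is denoted $k\otimes k$. Inequalities between operators are meant in the sense of quadratic forms.

The closed ball with center $x$ and radius $\ep$ is $B(x,\ep)$. Cubes have sides parallel to the axes, and an \emph{$L$-cube} is a cube of the form $L(q+[0,1)^n)$ with $q\in\zz n$. Sets of points are regarded as indexed families, so repetitions are allowed. Such a set is relatively separated if the number of its points in a unit cube is bounded. For $h\in\ell^\infty(\Lam;\rr n)$ we put $\Lam+h=\{\lam+h_\lam\}_{\lam\in\Lam}$. Then $D^-(\Lam+h)=D^-(\Lam)$.

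For a continuous kernel $K$ on $\rr n\times\rr n$ we write
\[
Kf(x)=\int K(x,y)f(y)\,dy=(f,k_x),\qquad k_x=\overline{K(x,\cdot)} .
\]

\begin{defn}\label{admissible}
Let $0\le\varrho\in L^\infty(\rr n)$. We call $K$ \emph{admissible with density $\varrho$} if the following hold.
\begin{enumerate}
\item[(K1)] $|K(x,y)|\le\Theta(|x-y|)$ with $\Theta$ nonincreasing and rapidly decreasing.
\item[(K2)] Every finite orthonormal system $\{f_i\}$ in the span of the functions $k_x$ satisfies $\sum_i|f_i|^2\le\varrho$ almost everywhere.
\item[(K3)] For all $\ep,R,\eta>0$ there are $C>0$ and a rapidly decreasing function $e$, with $0\le e(y)\le\eta\eabs y^{-n-1}$, such that
\[
|Kf(x)|^2\le C\int_{B(a,\ep)}|Kf|^2+\int e(y-a)|f(y)|^2\,dy
\]
whenever $f\in L^2(\rr n)$ and $|x-a|\le R$.
\end{enumerate}
A relatively separated set $\{z_\lam\}$ is \emph{$K$-sampling} if for some $C>0$
\begin{equation}\label{Ksampling}
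\|f\|^2\le C\Big(\|f-Kf\|^2+\sum_\lam|Kf(z_\lam)|^2\Big),\qquad f\in L^2(\rr n).
\end{equation}
\end{defn}

By (K1) and the Cauchy--Schwarz inequality,
\begin{equation}\label{local}
|Kf(x)|^2\le \|\Theta(|\cdot|)\|_{L^1}\int\Theta(|x-y|)\,|f(y)|^2\,dy .
\end{equation}
Hence for a relatively separated set $\Lam$ there is $C_0\ge1$ such that
\begin{equation}\label{bessel}
\|k_x\|^2\le C_0,\quad \|Kf\|^2\le C_0\|f\|^2,\quad \sum_{\lam\in\Lam}\ \sup_{B(\lam,1)}|Kf|^2\le C_0\|f\|^2 .
\end{equation}

For covariant kernels, (K3) is a qualitative property.

\begin{prop}\label{covariant}
Suppose that $x\mapsto k_x$ is continuous with values in $\cS(\rr n)$, and that
\[
K(x+a,y+a)=\overline{\chi_a(x)}\,K(x,y)\,\chi_a(y),\qquad x,y,a\in\rr n,
\]
with continuous functions $\chi_a$ of modulus one. Suppose also that $Kf=0$ whenever $f\in\cS'(\rr n)$ and $Kf$ vanishes on a ball. Then \textup{(K1)} and \textup{(K3)} hold. Moreover, if $\Lam$ is relatively separated, the set of $h\in\ell^\infty(\Lam;\rr n)$ for which $\Lam+h$ is $K$-sampling is open.
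\end{prop}

\begin{proof}
We have $|K(x,y)|=|k_0(y-x)|$, which gives (K1). By covariance it suffices to prove (K3) for $a=0$. Let $B=B(0,\ep)$ and $\eta'>0$. By the hypothesis and the Hahn--Banach theorem, every $k_x$ lies in the closure in $\cS$ of the functions $\int_Bc(z)k_z\,dz$ with $c\in L^2(B)$. Thus
\[
k_x=\int_Bc_x(z)k_z\,dz+r_x,\qquad \sup_y\,\eabs y^{n+1}|r_x(y)|<\eta' .
\]
The same $c_x$ serves for all points near $x$, so finitely many functions $c_x$ suffice for $|x|\le R$. The corresponding $r_x$ form a bounded subset of $\cS$. Since $|(f,r_x)|^2\le\|r_x\|_{L^1}\int|r_x||f|^2$, we obtain (K3) with $e=2\sup_{|x|\le R}\|r_x\|_{L^1}|r_x|$, if $\eta'$ is small.

Finally, covariance gives
\[
\big||Kf(a+x)|-|Kf(a)|\big|\le\int|k_x(y)-k_0(y)|\,|f(a+y)|\,dy ,
\]
and $k_x\to k_0$ in $\cS$ as $x\to0$. So a small uniform displacement of the points changes $(\sum_\lam|Kf(z_\lam)|^2)^{1/2}$ by at most a small multiple of $\|f\|$. This preserves \eqref{Ksampling}.
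\end{proof}

Let $\fy\in\cS(\rr d)$ with $\|\fy\|=1$. The orthogonal projection of $L^2(\rr{2d})$ onto $V_\fy L^2(\rr d)$ has the kernel
\begin{equation}\label{gaborkernel}
K(z,w)=(2\pi)^{-d}(\Pi(w)\fy,\Pi(z)\fy).
\end{equation}
For $u\in\cS'(\rr d)$ the function $V_\fy u$ is polynomially bounded and $KV_\fy u=V_\fy u$. For $f\in\cS'(\rr{2d})$ we have $Kf\in V_\fy\cS'(\rr d)$. See \cite[Chapter 11]{Grochenig1} for these facts.

We shall use the following description of the Gabor wave front set \cite[Section 3]{RW}. A point $z_0\ne0$ lies outside $WF_G(u)$ if and only if $V_\fy u$ is rapidly decreasing in an open cone containing $z_0$. This does not depend on $\fy\in\cS(\rr d)\setminus\{0\}$.

\section{Sampling up to a defect of small dimension}\label{greedysec}

In this section and the next, $K$ is admissible with density $\varrho$, and $\Lam\subseteq\rr n$ is relatively separated. We assume that for some $\delta>0$
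\begin{equation}\label{surplus}
\#(\Lam\cap Q)\ge\int_Q\varrho+\delta|Q|\qquad\mbox{for all sufficiently large cubes }Q.
\end{equation}
Our aim is to find a $K$-sampling set with one point in each ball $B_\lam=B(\lam,\ep)$.

The problem is invariant under the dilation that replaces $K(x,y)$, $\varrho(x)$ and $\Lam$ by $t^nK(tx,ty)$, $t^n\varrho(tx)$ and $\Lam/t$. So we may assume that every $1$-cube $Q$ contains at least $\int_Q\varrho+2$ points of $\Lam$, and at most $N_0$. We may also assume $\ep\le1$. We write $\Lam=\Lam_1\cup\Lam_2$, where $\Lam_2$ consists of one point from each $1$-cube. Then for every $L$-cube $Q$, $L\in\mathbb N$,
\begin{equation}\label{split}
\#(\Lam_1\cap Q)\ge\int_Q\varrho+|Q|,\qquad \#(\Lam_2\cap Q)=L^n .
\end{equation}

In the following result it is essential that $\mu$ does not depend on $L$.

\begin{prop}\label{greedy}
For every $\theta>0$ there are $\mu>0$ and $\ell\in\mathbb N$ with the following property. If $L$ is a multiple of $\ell$ and $Q$ is an $L$-cube, then there are points $z_\lam\in B_\lam$, $\lam\in\Lam_1\cap Q$, and an orthogonal projection $P$ such that
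\[
\mu P\le\sum_{\lam\in\Lam_1\cap Q}k_{z_\lam}\otimes k_{z_\lam},\qquad \int_Q\|(I-P)k_x\|^2\,dx\le\theta|Q| .
\]
\end{prop}

\begin{proof}
Let $0<\eta\le1$. We call a sequence $z_1,\dots,z_r$ \emph{$\eta$-free} if its points are taken from balls $B_\lam$ with distinct indices $\lam\in\Lam_1$, and each $k_{z_i}$ has squared distance at least $\eta$ from the span of its predecessors. Subsequences are again $\eta$-free.

The Gram determinant of the $k_{z_i}$ is at least $\eta^r$. By \eqref{bessel} the $r$ nonzero eigenvalues of $\sum k_{z_i}\otimes k_{z_i}$ are at most $C_0$. So if $s$ of them are smaller than $\mu<C_0$, then $\eta^r\le\mu^sC_0^{r-s}$, that is,
\begin{equation}\label{fewsmall}
s\le r\,\frac{\log(C_0/\eta)}{\log(C_0/\mu)} .
\end{equation}
We make two observations.

(a) \emph{Given $\eta$, the following holds for all large integers $\ell$. An $\eta$-free sequence leaves at least $|Q'|/2$ indices of $\Lam_1$ unused in each $\ell$-cube $Q'$.}

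Indeed, let $z_1,\dots,z_r$ be the subsequence with indices in $Q'$, so that $r\le N_0|Q'|$. By \eqref{fewsmall} there is $\mu$, independent of $\ell$, such that $s\le|Q'|/4$. Let $f_1,\dots,f_{r-s}$ be orthonormal eigenfunctions for the eigenvalues that are at least $\mu$. We use (K2) inside $Q'$, and $\mu\sum f_i\otimes f_i\le\sum k_{z_i}\otimes k_{z_i}$ outside $Q'$. This gives
\[
r-s=\sum_i\|f_i\|^2\le\int_{Q'}\varrho+\mu^{-1}\sum_{i=1}^r\|k_{z_i}\|^2_{\rr n\setminus Q'} .
\]
The last sum is $O(\ell^{n-1})$ by (K1). Thus $r\le\int_{Q'}\varrho+|Q'|/2$ for large $\ell$, and (a) follows from \eqref{split}.

Put $\theta_1=\theta/3$. Given a sequence, let $P_0$ be the projection onto the span of the $k_{z_i}$. We say that a cube is \emph{filled} if $\|(I-P_0)k_x\|^2\le\theta_1$ at all its points $x$.

(b) \emph{Given $\ell$, there is $\eta>0$ such that, if an $\ell$-cube $Q'$ is not filled and $\lam\in\Lam_1\cap Q'$, then $\|(I-P_0)k_z\|^2\ge\eta$ for some $z\in B_\lam$.}

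To see this, take $x\in Q'$ with $\|(I-P_0)k_x\|^2>\theta_1$, and let $f$ be the unit vector in the direction of $(I-P_0)k_x$. Then $|Kf(x)|^2>\theta_1$, and $|Kf(z)|\le\|(I-P_0)k_z\|$ for all $z$. Now apply (K3) with $a=\lam$, $R=\sqrt n\,\ell$ and $e\le\theta_1/2$.

Fix an integer $m\ge2C_0N_0/\theta_1$ and put $\eta_0=1$. For $i=1,\dots,m$ choose $\ell_i$, a multiple of the preceding one, so that (a) holds with $\eta_{i-1}$. Then choose $\eta_i\le\eta_{i-1}$ so that (b) holds with $\ell_i$. Let $\ell=\ell_m$, and let $Q$ be as in the statement.

Starting from the empty sequence, we perform $m$ rounds. In round $i$ we visit the $\ell_i$-cubes $Q'\subseteq Q$ in turn. As long as $Q'$ is not filled and contains an unused index, we append a point given by (b). After round $i$ the sequence is $\eta_i$-free. By (a), every $\ell_i$-cube $Q'$ that is still not filled has received at least $|Q'|/2$ points in this round.

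At most $N_0|Q|$ points are appended altogether, so some round appends at most $N_0|Q|/m$ points. The cubes left unfilled by that round have total volume at most $2N_0|Q|/m$. Since $P_0$ only increases, at the end we have
\[
\int_Q\|(I-P_0)k_x\|^2\,dx\le\theta_1|Q|+2C_0N_0|Q|/m\le2\theta_1|Q| .
\]

By \eqref{fewsmall} with $\eta=\eta_m$ there is $\mu$, independent of $Q$, such that $s\le\theta_1|Q|/C_0$. Let $P$ be the spectral projection of $\sum k_{z_i}\otimes k_{z_i}$ for $[\mu,\infty)$. Then $P_0-P$ is a projection of rank $s$, so \eqref{bessel} gives $\int\|(P_0-P)k_x\|^2dx\le C_0s\le\theta_1|Q|$. We finish by putting $z_\lam=\lam$ for the unused indices.
\end{proof}

We now put this in a form with local error terms. Given $L$, let $Q_q=L(q+[0,1)^n)$ and let $U_q$ be multiplication by the indicator function of $Q_q$. Given also points $z_\lam$, $\lam\in\Lam_1$, we define
\begin{align*}
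S_q&=(I-K)^*U_q(I-K)+\sum_{\lam\in\Lam_1\cap Q_q}k_{z_\lam}\otimes k_{z_\lam},&&q\in\zz n,\\
A_\lam&=\frac1{|B_\lam|}\int_{B_\lam}k_z\otimes k_z\,dz,&&\lam\in\Lam_2 .
\end{align*}

\begin{prop}\label{localineq}
There are $L\in\mathbb N$, points $z_\lam\in B_\lam$ for $\lam\in\Lam_1$, a constant $C\ge1$, and nonnegative rapidly decreasing sequences $e,e_1$ on $\zz n$ with $\sum e\le1/4$ and $\sum e_1\le C$, such that the following holds. Put $E_q=\sum_{p}e(q-p)U_p$. For every $q\in\zz n$ there is a bounded operator $P_q\ge0$ with $\rank P_q\le L^n/16$ such that
\begin{align}
U_q&\le CS_q+P_q+E_q,\label{ineqb}\\
U_q&\le C(S_q+A_\lam)+E_q,&&\lam\in\Lam_2\cap Q_q,\label{ineqa}\\
k_z\otimes k_z&\le\textstyle\sum_pe_1(q-p)U_p,&& z\in B_\lam,\quad\lam\in\Lam_2\cap Q_q.\label{ineqc}
\end{align}
\end{prop}

\begin{proof}
Put $\eta=3^{-n}/100$ and apply Proposition \ref{greedy} with $\theta=\eta/16$ to each cube $Q=Q_q$. The operator
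\[
X=\int_Q(I-P)k_x\otimes(I-P)k_x\,dx
\]
has trace at most $\theta L^n$. Hence $X\le\eta I+X'$ with $X'\ge0$ of rank at most $L^n/16$. From $Kf(x)=(Pf,k_x)+(f,(I-P)k_x)$ we obtain
\begin{equation}\label{nonlocal}
\|Kf\|_Q^2\le\frac{2C_0}{\mu}\sum_{\lam\in\Lam_1\cap Q}|Kf(z_\lam)|^2+2(X'f,f)+2\eta\|f\|^2 .
\end{equation}

Let $U$ be multiplication by the indicator function of $Q^*$, the union of $Q$ and its $3^n-1$ neighbors. If $L\ge4$ and $x$ is within distance $1$ of $Q$, then \eqref{local} bounds $|K(f-Uf)(x)|^2$ by a constant times
\[
\mathcal R=\sum_{p\ne q}\Theta\big(L|q-p|_\infty/4\big)\,\|f\|^2_{Q_p}.
\]
We apply \eqref{nonlocal} to $Uf$, and use
\begin{equation}\label{triangle}
\|f\|_Q^2\le2\|f-Kf\|_Q^2+2\|Kf\|_Q^2 .
\end{equation}
With a constant $C'$ independent of $L$ and $q$, this yields
\[
\|f\|_Q^2\le C'(S_qf,f)+8(UX'Uf,f)+8\eta\|f\|^2_{Q^*}+C'L^n\mathcal R .
\]
The last two terms have the form $\sum_pe'(q-p)\|f\|_{Q_p}^2$ with $e'$ rapidly decreasing. Since $\Theta$ is rapidly decreasing, we can fix $L$ so large that $\sum e'\le1/8$. This gives \eqref{ineqb} with $P_q=8UX'U$ and any $e\ge e'$.

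Next we integrate (K3) over $x\in Q$, with $a=\lam$, $R=\sqrt n\,L$ and a sufficiently small tolerance. By \eqref{triangle} we get \eqref{ineqa} with a rapidly decreasing error sequence $e''$ such that $\sum e''\le1/8$. We take $e=e'+e''$. Finally, \eqref{ineqc} follows from \eqref{local}.
\end{proof}

\section{Removal of the defect}\label{weightsec}

We keep the objects given by Proposition \ref{localineq}, and define the bounded operator $S_*=\sum_qS_q$. Summing \eqref{ineqa} over $q$ gives
\begin{equation}\label{averaged}
S_*+\sum_{\lam\in\Lam_2}A_\lam\ge\frac1{2C}\,I .
\end{equation}
It remains to replace each average $A_\lam$ by a single term $k_z\otimes k_z$. As a preparation we weight the $A_\lam$ so that none of them carries a large part of the sum.

\begin{prop}\label{weights}
There is $m_0>0$ such that for every $\kappa>0$ there are weights $w_\lam\in[m_0,1]$, $\lam\in\Lam_2$, for which the operator
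\[
S=S(w)=\kappa I+S_*+\sum_{\lam\in\Lam_2}w_\lam A_\lam
\]
satisfies $w_\lam\tr(S^{-1}A_\lam)\le1/4$ for all $\lam\in\Lam_2$.
\end{prop}

\begin{proof}
Consider the map that sends $w\in[0,1]^{\Lam_2}$ to the weights
\[
\min\big(1,\ (4\tr(S(w)^{-1}A_\lam))^{-1}\big),\qquad\lam\in\Lam_2 .
\]
It preserves the order, and its values are at least $\min(1,\kappa/(4C_0))$. Starting from $w=1$, its iterates decrease to a limit $w$. The inverses of the corresponding operators converge strongly, and $A_\lam$ is of trace class, so $w$ is a fixed point. Thus $w_\lam\tr(S^{-1}A_\lam)\le1/4$, with equality if $w_\lam<1$, and $m=\inf w_\lam>0$. We must bound $m$ from below independently of $\kappa$.

Put $\Delta=32C^2$ and choose $N$ with $\Delta^{n/N}\le\sqrt2$. By dominated convergence there is $\tau\in(0,1]$ such that
\[
\sum_qe(q)(1+\tau|q|)^N\le\frac12,\qquad\sum_qe_1(q)(1+\tau|q|)^N\le2C .
\]
Choose $\lam_0\in\Lam_2$ with $w_{\lam_0}\le2m$, say $\lam_0\in Q_{q_0}$, and put
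\[
\omega_q=(1+\tau|q-q_0|)^{-N},\qquad U_\omega=\sum_q\omega_qU_q .
\]
Since $\omega_q\le(1+\tau|q-p|)^N\omega_p$, we have
\begin{equation}\label{moderate}
\sum_q\omega_qE_q\le\frac12\,U_\omega,\qquad\omega_q\,k_z\otimes k_z\le2C\,U_\omega ,
\end{equation}
the latter for $z$ as in \eqref{ineqc}. For $a\ge m$ define
\[
J(a)=\bigcup_q\{\lam\in\Lam_2\cap Q_q:\ w_\lam\le a\,\omega_q\}.
\]
Then $\lam_0\in J(2m)$. Only cubes with $a\,\omega_q\ge m$ contribute, so
\begin{equation}\label{polygrowth}
\#J(a)\le(3L/\tau)^n\,(a/m)^{n/N}.
\end{equation}
We claim that
\begin{equation}\label{doubling}
\#J(\Delta a)\ge2\,\#J(a)\qquad\mbox{if}\quad\Delta a\le1 .
\end{equation}

Put $b=\Delta a$, and call $q$ \emph{bad} if $\Lam_2\cap Q_q\subseteq J(b)$. By \eqref{split} there are at most $L^{-n}\#J(b)$ bad indices. So the sum $P$ of the operators $P_q$ with $q$ bad satisfies
\[
\rank P\le\frac1{16}\,\#J(b).
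\]
If $q$ is bad, we multiply \eqref{ineqb} by $b\,\omega_q\le1$. Otherwise there is $\lam\in\Lam_2\cap Q_q$ with $w_\lam>b\,\omega_q$, and we multiply \eqref{ineqa}, for this $\lam$, by $b\,\omega_q$. Summing over $q$ and using \eqref{moderate}, we find
\[
b\,U_\omega\le CS+P+\frac b2\,U_\omega,\qquad\mbox{so that}\qquad U_\omega\le\frac{2C}b\,(S+P).
\]
For $\lam\in J(a)$ and $z\in B_\lam$ it follows from \eqref{moderate} that
\[
w_\lam\,k_z\otimes k_z\le2Ca\,U_\omega\le\frac18\,(S+P).
\]
Hence $w_\lam((S+P)^{-1}k_z,k_z)\le1/8$, and by averaging, $w_\lam\tr((S+P)^{-1}A_\lam)\le1/8$. On the other hand $w_\lam\le a<1$, so $w_\lam\tr(S^{-1}A_\lam)=1/4$.

The operator $Y=S^{-1}-(S+P)^{-1}$ satisfies $0\le Y\le S^{-1}$ and $\rank Y\le\rank P$. Therefore
\[
\frac18\,\#J(a)\le\sum_{\lam\in J(a)}w_\lam\tr(YA_\lam)\le\tr(S^{1/2}YS^{1/2})\le\rank P\le\frac1{16}\,\#J(b),
\]
which proves \eqref{doubling}.

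If $k\geq 0$ is an integer with $2m\Delta^k\le1$, then \eqref{doubling} and \eqref{polygrowth} give
\[
2^k\le\#J(2m\Delta^k)\le(3L/\tau)^n\,2^{n/N}\,2^{k/2}.
\]
Thus $k\le k_0$ for an integer $k_0$ that does not depend on $\kappa$, and $m\ge\Delta^{-k_0-1}/2$.
\end{proof}

The selection rests on a lower bound for sums of random rank one matrices. The proof follows the barrier method of \cite{MSS2}, in the version of \cite{Tao}, with the lower barrier of \cite{BSS} in place of the upper one.

\begin{lem}\label{lowerMSS}
Let $v_1,\dots,v_M$ be independent random vectors in $\mathbb C^N$, each taking finitely many values. Let $H_j=\mathbb E(v_j\otimes v_j)$ and $H_0\ge0$. If $H_0+\dots+H_M=I$ and $\tr H_j\le1/4$ for $j\ge1$, then with positive probability
\[
H_0+\sum_{j=1}^Mv_j\otimes v_j\ge\frac1{12}\,I .
\]
\end{lem}

\begin{proof}
Writing $H_0$ as a sum of small deterministic rank one terms, we may assume $H_0=0$. Put $p_0(z)=\det(\sum z_jH_j)$ and $\mathbf 1=(1,\dots,1)$. By \cite[Theorem 4.1]{MSS2} and the homogeneity of $p_0$,
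\begin{equation}\label{mixed}
\mathbb E\det\Big(\sum_jv_j\otimes v_j-xI\Big)=\Big(\prod_j(1+\partial_j)\,p_0\Big)(-x\mathbf 1).
\end{equation}
The characteristic polynomials of the outcomes form an interlacing family \cite[Theorem 4.5]{MSS2}. Hence \eqref{mixed} has only real roots, and for some outcome the smallest eigenvalue is at least the smallest root of \eqref{mixed}, see \cite[Section 2]{MSS3}. It suffices to show that there are no roots $x\le1/12$.

A real polynomial $p$ is \emph{stable} if it has no zeros in the region where all variables have positive imaginary part. Then $\Phi_i=\partial_ip/p$ has nonpositive imaginary part in that region. The polynomial $p_0$ is stable, and $1+\partial_j$ preserves stability \cite[Section 3]{MSS2}. We say that $y\in\rr M$ is \emph{above the roots} of $p$ if $p>0$ on $y+[0,\infty)^M$.

Let $p$ be stable, let $y$ be above its roots, and let $u_j$ be the $j$th basis vector. The zeros of $s\mapsto p(y+su_j)$ are negative real numbers $-r_k$, and $\Phi_j(y)=\sum_k1/r_k\geq0$. The real rational function $s\mapsto\Phi_i(y+su_j)$ has nonpositive imaginary part for $\operatorname{Im}s>0$, and it is nonnegative for $s\ge0$. Therefore
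\begin{equation}\label{pick}
\Phi_i(y+su_j)=c+\sum_k\frac{b_k}{s+r_k},\qquad b_k\ge0 .
\end{equation}
In particular the $\Phi_i$ are nonincreasing in each variable above the roots.

Suppose in addition that $\Phi_i(y)\le1$ for all $i$. Put $y'=y-u_j/3$ and $\widetilde p=(1+\partial_j)p$. We claim that $y'$ is above the roots of $\widetilde p$, and that $\widetilde\Phi_i=\partial_i\widetilde p/\widetilde p$ satisfies $\widetilde\Phi_i(y')\le1$ for all $i$.

At every point of $y+[0,\infty)^M$ we have $\Phi_j\le1$, so all the corresponding $r_k$ are at least $1$. Hence $y'$ is above the roots of $p$, and thus of $\widetilde p=(1+\Phi_j)p$. Moreover $\Phi_j(y')=\sum_k(r_k-1/3)^{-1}\le3/2$. Since $\widetilde\Phi_i=\Phi_i+\partial_j\Phi_i/(1+\Phi_j)$, \eqref{pick} gives
\[
\widetilde\Phi_i(y')-\Phi_i(y)\le\sum_kb_k\left(\frac{1/3}{r_k(r_k-1/3)}-\frac{2/5}{(r_k-1/3)^2}\right)\le0 .
\]
This proves the claim.

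The point $\mathbf 1/4$ is above the roots of $p_0$, and there $\Phi_i=4\tr H_i\le1$. Applying the claim for $j=1,\dots,M$, we find that $-\mathbf 1/12$ is above the roots of $\prod_j(1+\partial_j)p_0$, as required.
\end{proof}

We can now prove the general theorem.

\begin{thm}\label{abstractthm}
Let $K$ be admissible with density $\varrho$, and let $\Lam\subseteq\rr n$ be relatively separated and satisfy \eqref{surplus} for some $\delta>0$. Then for every $\ep>0$ there are points $z_\lam$ with $|z_\lam-\lam|\le\ep$ such that $\{z_\lam\}_{\lam\in\Lam}$ is $K$-sampling.
\end{thm}

\begin{proof}
The points $z_\lam$ with $\lam\in\Lam_1$ are those of Proposition \ref{localineq}. We apply Proposition \ref{weights} with $\kappa=m_0/(48C)$. By \eqref{averaged} we have $S\ge24\kappa I$.

Let $\mathscr H_i$ be increasing finite-dimensional subspaces with dense union in $L^2(\rr n)$, and let $\pi_i$ be the orthogonal projection onto $\mathscr H_i$. Let $F_i$ be increasing finite sets with union $\Lam_2$. The operator $T_i=\pi_iS\pi_i$ is invertible on $\mathscr H_i$, and $\pi_iT_i^{-1}\pi_i\le S^{-1}$. For $\lam\in F_i$ consider the independent random vectors
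\[
v_\lam=w_\lam^{1/2}\,T_i^{-1/2}\pi_ik_z,\qquad z\ \mbox{uniformly distributed in }B_\lam .
\]
They satisfy $\mathbb E\|v_\lam\|^2\le w_\lam\tr(S^{-1}A_\lam)\le1/4$. By Carath\'eodory's theorem we may replace the distribution of $z$ by a finitely supported one without changing $\mathbb E(v_\lam\otimes v_\lam)$. Lemma \ref{lowerMSS} then gives points $z_\lam^i\in B_\lam$ such that, for $f\in\mathscr H_i$,
\[
\frac1{12}(Sf,f)\le\kappa\|f\|^2+(S_*f,f)+\sum_{\lam\in F_i}|Kf(z_\lam^i)|^2+\sum_{\lam\in\Lam_2\setminus F_i}(A_\lam f,f).
\]

Along a subsequence $z^i_\lam\to z_\lam\in B_\lam$ for every $\lam\in\Lam_2$. By \eqref{bessel} and dominated convergence we obtain
\[
\kappa\|f\|^2\le(S_*f,f)+\sum_{\lam\in\Lam_2}|Kf(z_\lam)|^2=\|f-Kf\|^2+\sum_{\lam\in\Lam}|Kf(z_\lam)|^2 ,
\]
first for $f\in\bigcup\mathscr H_i$, and then for all $f\in L^2(\rr n)$ by continuity.
\end{proof}

\section{Gabor frames and sampling sets}\label{framesec}

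We begin with \eqref{mainintro}, in a more complete form.

\begin{thm}\label{mainthm}
Let $\fy\in\cS(\rr d)$ satisfy \eqref{UC} and let $\Lam\subseteq\rr{2d}$ be relatively separated. Let $\mathscr U$ be the set of $h\in\ell^\infty(\Lam;\rr{2d})$ such that $\{\Pi(\lam+h_\lam)\fy\}_{\lam\in\Lam}$ is a frame for $L^2(\rr d)$. If $D^-(\Lam)>(2\pi)^{-d}$ then $\mathscr U$ is open and dense. Otherwise $\mathscr U$ is empty.
\end{thm}

\begin{proof}
The last statement is \eqref{density}. For the first we may assume $\|\fy\|=1$. The kernel \eqref{gaborkernel} satisfies the hypotheses of Proposition \ref{covariant}, by \eqref{UC} and because $\Pi(z+a)$ is a unimodular multiple of $\Pi(a)\Pi(z)$. Since $K$ is an orthogonal projection, Bessel's inequality gives (K2) with $\varrho=\|k_z\|^2=(2\pi)^{-d}$.

The map $(2\pi)^{-d/2}V_\fy$ is an isometry onto the range of $K$, and the upper frame bound follows from \eqref{bessel}. So a relatively separated set generates a frame if and only if it is $K$-sampling. Thus $\mathscr U$ is open by Proposition \ref{covariant}. It is dense by Theorem \ref{abstractthm}, applied to each of the sets $\Lam+h$.
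\end{proof}

\begin{prop}\label{windows}
Condition \eqref{UC} holds if $\fy\neq0$ and $|\fy(x)|+|\widehat\fy(x)|\le Ce^{-c|x|}$ for some $C,c>0$. The windows that satisfy \eqref{UC} form a dense $G_\delta$ subset of $\cS(\rr d)$.
\end{prop}

\begin{proof}
By \cite{CCK} the exponential bounds imply $|x^\alpha\partial^\beta\fy|\le A^{1+|\alpha|+|\beta|}\alpha!\beta!$ for some $A>0$. Hence $z\mapsto\Pi(z)\fy$ is real analytic with values in $\cS$. So $V_\fy u$ is real analytic for $u\in\cS'$, and \eqref{UC} follows.

By the Hahn--Banach theorem, \eqref{UC} means that the span of $\{\Pi(z)\fy:z\in B\}$ is dense in $\cS$ for every ball $B$ with rational center and radius. This is a countable intersection of open conditions on $\fy$. It holds for all nonzero finite linear combinations of Hermite functions, and these are dense in $\cS$.
\end{proof}

By Baire's theorem, a single arbitrarily small perturbation of $\Lam$ serves for any countable family of such windows, for instance for all Hermite functions.

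For a compact set $\Sigma\subseteq\rr n$, let $PW_\Sigma$ be the space of $f\in L^2(\rr n)$ with $\supp\widehat f\subseteq\Sigma$. A set $\{z_\lam\}$ is sampling for $PW_\Sigma$ if $\sum|f(z_\lam)|^2$ is comparable to $\|f\|^2$ on this space. By Landau's theorem \cite{Landau} this requires a lower density of at least $(2\pi)^{-n}|\Sigma|$.

\begin{thm}\label{PWthm}
Let $\Lam\subseteq\rr n$ be relatively separated. For all $h$ in a dense $G_\delta$ subset of $\ell^\infty(\Lam;\rr n)$, the set $\Lam+h$ is sampling for every space $PW_\Sigma$ with $\Sigma$ compact and $(2\pi)^{-n}|\Sigma|<D^-(\Lam)$.
\end{thm}

\begin{proof}
Given such a $\Sigma$, choose a real $\psi\in C_c^\infty(\rr n)$ with $\psi=1$ on $\Sigma$ and
\[
\varrho:=(2\pi)^{-n}|\supp\psi|<D^-(\Lam).
\]
Let $K$ be the Fourier multiplier $\psi(D)$. For $f\in\cS'$ the function $Kf$ is entire, so Proposition \ref{covariant} applies with $\chi_a=1$. The functions $k_x$ belong to $PW_{\supp\psi}$, whose reproducing kernel equals $\varrho$ on the diagonal. This gives (K2).

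By Theorem \ref{abstractthm} and Proposition \ref{covariant}, $\Lam+h$ is $K$-sampling for all $h$ in an open dense set. Since $Kf=f$ on $PW_\Sigma$, it is then sampling for $PW_\Sigma$. Every $\Sigma$ as in the statement is contained in a finite union of closed cubes with rational vertices that satisfies the same inequality. There are countably many such unions, so the result follows from Baire's theorem.
\end{proof}

Next let $\phi\in C^2(\mathbb C^m)$ be real, with complex Hessian between $cI$ and $CI$ for some $C,c>0$. Let $\mathscr F_\phi$ be the space of entire functions $F$ with $Fe^{-\phi}\in L^2$, and let $K$ be the orthogonal projection of $L^2(\mathbb C^m)$ onto $e^{-\phi}\mathscr F_\phi$. We use two facts from \cite{Delin,Lindholm}. The kernel $K(x,y)$ decays exponentially in $|x-y|$, uniformly. On every ball of radius $R$ the weight $\phi$ differs from the real part of a holomorphic function by at most a constant that depends only on $R$ and $C$.

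\begin{thm}\label{Fockthm}
Let $\Lam\subseteq\mathbb C^m$ be relatively separated and satisfy \eqref{surplus} with $\varrho(x)=K(x,x)$. Then for every $\ep>0$ there are points $z_\lam$ with $|z_\lam-\lam|\le\ep$ such that $\sum_\lam|F(z_\lam)|^2e^{-2\phi(z_\lam)}$ is comparable to $\|Fe^{-\phi}\|^2$ on $\mathscr F_\phi$.
\end{thm}

\begin{proof}
Conditions (K1) and (K2) hold, so by Theorem \ref{abstractthm} and \eqref{bessel} it suffices to verify (K3). We may assume $R\ge\ep$. On $B(a,2R)$ the function $|Kf|$ is comparable to $|G|$ for a holomorphic function $G$, with constants that do not depend on $a$ or $f$. By Montel's theorem and the identity theorem, for every $\eta'>0$ there is $C'$ such that all holomorphic $G$ satisfy
\[
\sup_{B(a,R)}|G|^2\le C'\int_{B(a,\ep)}|G|^2+\eta'\sup_{B(a,2R)}|G|^2 .
\]
We estimate the last supremum by \eqref{local} and take $\eta'$ small.
\end{proof}

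The density hypothesis of Theorem \ref{Fockthm} is also necessary, by the strict inequality in \cite{GHOR}.

\section{Detection of the Gabor wave front set}\label{w fsec}\label{wfsec}

We now determine the density of Gabor coefficients that is needed to find the singularities in a given cone. Only the points inside the cone matter.

\begin{thm}\label{WFthm}
Let $\fy\in\cS(\rr d)$ satisfy \eqref{UC}, let $\Gamma\subseteq\rr{2d}\setminus\{0\}$ be an open cone, let $\Lam\subseteq\rr{2d}$ be relatively separated, and let $\delta>0$.
\begin{enumerate}
\item Suppose $\#(\Lam\cap Q)\ge((2\pi)^{-d}+\delta)|Q|$ for all large cubes $Q\subseteq\Gamma$. Then for every $\ep>0$ there are points $z_\lam$ with $|z_\lam-\lam|\le\ep$ that have the following property. For $u\in\cS'(\rr d)$ and $z_0\in\Gamma$, we have $z_0\notin WF_G(u)$ if and only if there is an open cone $\Gamma_0\ni z_0$ such that
\begin{equation}\label{decay}
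\sup_{z_\lam\in\Gamma_0}\eabs{z_\lam}^N|V_\fy u(z_\lam)|<\infty\qquad\forall N\ge0 .
\end{equation}
\item Suppose $\#(\Lam\cap Q)\le((2\pi)^{-d}-\delta)|Q|$ for all large cubes $Q\subseteq\Gamma$. Then for every $z_0\in\Gamma$ there is $u\in\cS'(\rr d)$ such that $z_0\in WF_G(u)$, although $V_\fy u$ is rapidly decreasing on $\Lam$.
\end{enumerate}
\end{thm}

\begin{proof}
We assume $\|\fy\|=1$ and let $K$ be the kernel \eqref{gaborkernel}.

(1) Fix a large $L$, and add points to $\Lam$ in the $L$-cubes that are not contained in $\Gamma$, so that $D^-(\Lam)>(2\pi)^{-d}$. A closed cone in $\Gamma$ contains only finitely many of the new points, even after a bounded perturbation. So they do not affect the assertion. By Theorem \ref{mainthm} we can choose $\{z_\lam\}$ to be $K$-sampling.

If $z_0\notin WF_G(u)$ then \eqref{decay} is immediate. For the converse, let $F=V_\fy u$, let $N$ be large, and put
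\[
f(x)=(1+\tau|x-z|)^{-N}F(x)\in L^2(\rr{2d}),
\]
where $z\in\rr{2d}$ and $0<\tau\le1$. Since $KF=F$,
\[
|Kf(x)-f(x)|\le\int\Theta(|x-y|)\big((1+\tau|x-y|)^N-1\big)|f(y)|\,dy .
\]
Hence $Kf-f$ has norm at most $C_N\tau\|f\|$ in $L^2$, in $L^\infty$, and in $\ell^2(\{z_\lam\})$. For small $\tau$, independent of $z$, \eqref{Ksampling} gives $\|f\|^2\le C\sum|f(z_\lam)|^2$. Also $|F(z)|=|f(z)|\le C\|f\|$. Thus for all large $N$
\[
|F(z)|^2\le C_N\sum_\lam\eabs{z-z_\lam}^{-2N}|F(z_\lam)|^2,\qquad z\in\rr{2d}.
\]
Let $z$ lie in a closed conic neighborhood of $z_0$ inside $\Gamma_0$. The terms with $z_\lam\in\Gamma_0$ are controlled by \eqref{decay}. For the others $|z-z_\lam|\ge c(|z|+|z_\lam|)$, and $F$ is polynomially bounded. It follows that $F$ is rapidly decreasing in that neighborhood.

(2) Let $Q_j$ be the cube with center $4^jz_0$ and side $2^j$. Let $Q_j'$ be the concentric cube with side $2^jt$, where $t>1$ is so close to $1$ that $t^{2d}((2\pi)^{-d}-\delta)<(2\pi)^{-d}$. For large $j$ the cubes $Q_j'$ are disjoint and lie in $\Gamma$.

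We use Landau's eigenvalue count. The operator $T_j=K1_{Q_j}K$ satisfies $0\le T_j\le I$ and
\[
\tr T_j=(2\pi)^{-d}|Q_j|,\qquad\tr(T_j-T_j^2)=\int_{Q_j}\int_{\rr{2d}\setminus Q_j}|K|^2=o(|Q_j|).
\]
So it has $((2\pi)^{-d}-o(1))|Q_j|$ eigenvalues in $[1/2,1]$. For large $j$, the span of the corresponding eigenfunctions therefore contains a unit vector $F_j$ that vanishes on $\Lam\cap Q_j'$.

We have $\|F_j\|^2_{Q_j}\ge1/2$, and $F_j=K1_{Q_j}G_j$ with $\|G_j\|\le2$. Hence $|F_j(z)|\le2\|k_z\|_{Q_j}$. Outside $Q_j'$ the distance from $z$ to $Q_j$ is at least $c\max(2^j,\eabs z^{1/2})$, so there $|F_j(z)|\le C_N2^{-j}\eabs z^{-N}$ for every $N$.

The sum $F$ of the $F_j$ over large $j$ is bounded and satisfies $KF=F$. Thus $F=V_\fy u$ for some $u\in\cS'(\rr d)$. It is rapidly decreasing on $\Lam$, whereas $\sup_{Q_j}|F|\ge c\,2^{-jd}$ for large $j$. Therefore $z_0\in WF_G(u)$.
\end{proof}

We close with two examples concerning the hypotheses of Theorem \ref{mainthm}.

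\begin{example}\label{exrandom}
Let $d=2$ and let $\fy$ be the standard Gaussian. Let $\Lam$ be the product of a lattice of density less than $(2\pi)^{-1}$ in the $(x_1,\xi_1)$-plane and a very fine lattice in the $(x_2,\xi_2)$-plane. Then $D^-(\Lam)$ is as large as we please, but a nonzero tensor product $f\in L^2(\rr 2)$ is orthogonal to every $\Pi(\lam)\fy$. So the perturbation cannot be omitted.

If the points are displaced independently and uniformly in small balls, then almost surely there are arbitrarily large regions where all displacements are arbitrarily small. Testing on lattice shifts of $f$ shows that the resulting system is not a frame. Nevertheless, by Theorem \ref{mainthm}, the displacements that do give frames are open and dense in the uniform topology.
\end{example}

\begin{example}
Let $d=1$, let $\fy$ be supported in $[0,1]$, and let $\Lam=2\mathbb Z\times\beta\mathbb Z$ with $\beta>0$ small. If the points are moved by at most $1/4$, all the functions $\Pi(z_\lam)\fy$ vanish on $(5/4,7/4)$. So no small perturbation gives a frame, however large the density, and \eqref{UC} cannot be dropped.
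\end{example}

\end{document}
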